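\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\sn}{\mathfrak S_n}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\be}{\mathbf e}
\newcommand{\wC}{\widetilde C}
\newcommand{\tw}{\widetilde\omega}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\SP}{\#\mathsf P}

\begin{document}
\title[Flow trees and monomial traces]{Flow trees and a subtraction-free rule for monomial traces and irreducible characters of the Hecke algebra}
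\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a subtraction-free rule for the value of every monomial trace of the type $A$ Hecke algebra, and hence of every irreducible character, at every product $(1+T_{s_{i_1}})\cdots(1+T_{s_{i_m}})$. The rule applies more generally to products of parabolic Kazhdan--Lusztig elements. It counts explicitly defined sequences of trees which can be recognized in polynomial time, so that each coefficient of each evaluation is a $\SP$ function. This extends the rule of Kaliszewski, Lambright and Skandera for induced sign characters, and solves the problem posed at the end of their paper. The proof uses no geometry.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Write $v=q^{1/2}$. The \emph{Hecke algebra} $H_n(q)$ of the symmetric group $\sn$ is generated over $\Z[v,v^{-1}]$ by elements $T_{s_1},\dots,T_{s_{n-1}}$ which obey the braid relations and $(T_{s_i}-q)(T_{s_i}+1)=0$. It has a natural basis $\{T_w\}$ and a Kazhdan--Lusztig basis, which we normalize as $\wC_w=\sum_{u\le w}P_{u,w}(q)T_u$. For an interval $J\subseteq[n]$, the sum $\wC_J$ of the $T_w$ over all permutations $w$ of $J$ belongs to the second basis. We study the products
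\begin{equation}\label{eq:D}
 D=\wC_{J_1}\cdots\wC_{J_m},
 \qquad\text{and we put}\qquad
 \ell(D)=\tbinom{|J_1|}2+\dots+\tbinom{|J_m|}2 .
\end{equation}
Intervals of size two give the products
\begin{equation}\label{eq:wiring}
 (1+T_{s_{i_1}})\cdots(1+T_{s_{i_m}}),
\end{equation}
and these already span $H_n(q)$.

Traces on $H_n(q)$ correspond linearly to symmetric functions of degree $n$. The irreducible character $\chi_q^\lambda$, the induced sign character $\epsilon_q^\lambda$ and the \emph{monomial trace} $\phi_q^\lambda$ correspond to $s_\lambda$, $e_\lambda$ and $m_\lambda$. Thus
\begin{equation}\label{eq:kostka}
 \chi_q^\lambda=\sum_{\mu\vdash n}K_{\lambda,\mu}\,\phi_q^\mu,
 \qquad
 \epsilon_q^\lambda=\sum_{\mu\vdash n}K_{\mu^{\top},\lambda}\,\chi_q^\mu ,
\end{equation}
where the $K_{\lambda,\mu}$ are the Kostka numbers. A subtraction-free rule for monomial traces therefore gives one for every character. No finer integer basis of traces can have such a rule. Indeed, if $J_1,\dots,J_m$ partition $[n]$ into blocks of sizes $\mu$, then at $q=1$ we have $\phi^\lambda(D)=\delta_{\lambda,\mu}\,\mu_1!\cdots\mu_m!$. So an integer combination of the $\phi_q^\lambda$ with a negative coefficient takes a value outside $\N[q]$ at some product (\ref{eq:D}).

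Haiman \cite{Haiman} proved that $\chi_q^\lambda(\wC_w)\in\N[q]$ for all $w$, which implies $\chi_q^\lambda(D)\in\N[q]$. He conjectured the same for $\phi_q^\lambda$. For the products (\ref{eq:D}) at $q=1$, this is a conjecture of Stembridge \cite{Stem}. Recent work treats hook shapes \cite{McN,Hook}, and two-row shapes at $q=1$ \cite{GN}. See \cite{Pyl} for an approach by cylindrical networks, and for a report on a preprint of Tang concerning totally nonnegative matrices. The table shows where subtraction-free rules can be found.

\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|c|}
\hline
trace & $\wC_w$, $w$ avoiding $3412$, $4231$ & products (\ref{eq:wiring}) & products (\ref{eq:D})\\
\hline
$\epsilon_q^\lambda$ & \cite{CHSS} & \cite{KLS} & \cite{CS}\\
$\chi_q^\lambda$ & \cite{CHSS} & Section~\ref{s:eval} & Section~\ref{s:eval}\\
$\phi_q^\lambda$ & \cite{OAI} & Section~\ref{s:eval} & Section~\ref{s:eval}\\
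\hline
\end{tabular}
\end{center}

By \cite{CHSS}, the evaluations in the first column are coefficients of the chromatic quasisymmetric functions of Shareshian and Wachs \cite{SW}. Those of $\phi_q^\lambda$ were shown to be nonnegative at $q=1$ by Hikita \cite{Hikita}, and coefficientwise in \cite{OAI}. The rule in \cite{OAI} is a terminating procedure whose running time may be large. It uses multiplicities which are defined as dimensions of graded vector spaces.

Kaliszewski, Lambright and Skandera asked for a combinatorial interpretation of $\chi_q^\lambda$ at the products (\ref{eq:wiring}) \cite[Prob.\,6.1]{KLS}. We prove in Theorem~\ref{t:main} that
\[
 \phi_q^\lambda(D)=\sum_H q^{(\ell(D)+\ind(H))/2}
\]
for all $\lambda$ and all $D$, where $H$ varies over certain sequences of trees called \emph{histories}. Histories are defined by linear inequalities, and each one contributes a single power of $q$. By Theorem~\ref{t:sharp}, the coefficients of $\phi_q^\lambda(D)$ and $\chi_q^\lambda(D)$ belong to $\SP$, which is the usual formal meaning of having a combinatorial interpretation \cite{Pak}. The rule is recursive, and is less simple than the tableau rule of \cite{KLS}. It does not settle Haiman's conjecture for arbitrary $\wC_w$.

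The proof has two halves. The first identifies $m_\lambda$, evaluated on a cylindrical network, with a quantum theta function in the sense of \cite{GHKK,DM}. An identification of this kind is the central step of \cite{OAI} for unit interval graphs. Our argument by a Dehn twist is close to the rotations used there, and to the method of Mandel and Qin \cite{MQ}. Davison and Mandel \cite{DM} proved that quantum theta functions are positive, but their proof rests on Donaldson--Thomas theory and does not say what is being counted. (At $q=1$, a positive rule for scattering in rank two is given in \cite{BLM}.) The second half, which is the main new ingredient, supplies the objects to be counted. It alternates an expansion over attractor flow trees \cite{KS,AP,AB} with an operation called \emph{unfolding}. This is an algebraic form of torus localization on quiver moduli \cite{Weist}, applied at all vertices of a tree at once. Together the two operations reduce everything to the pentagon identity.

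Section~\ref{s:tori} treats quantum tori and flow trees. Section~\ref{s:ladders} expresses $\phi_q^\lambda(D)$ as a sum of values of trees, and Section~\ref{s:unfold} computes the value of a tree without subtraction. The rule and its consequences appear in Section~\ref{s:eval}, and two remaining questions in Section~\ref{s:probs}.

\section{Quantum tori and flow trees}\label{s:tori}

The results of this section are versions of known facts about scattering diagrams \cite{KS,GHKK,DM,AB}. We prove them in the form that we need.

\subsection{Factorization of series}

An \emph{alphabet} is a totally ordered set $I$, possibly infinite, with an alternating integer form $\omega$ on the free abelian group $\Z I$. We call the values of $\omega$ \emph{pairings}. Write $\be_i$ for the basis vectors, $|u|$ for the sum of the coordinates of $u$, and $\omega_\gamma$ for the functional $\omega(\cdot,\gamma)$. Monomials multiply by
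\begin{equation}\label{eq:torus}
 z^uz^{u'}=v^{\omega(u,u')}z^{u+u'} .
\end{equation}
A \emph{series} is a formal $\Q(v)$-linear combination $g$ of the $z^u$, $u\in\N I$, with constant term $1$. The series form a group. The \emph{support} of $g$ is the set of $u\ne0$ for which the coefficient $[z^u]g$ is nonzero.

A \emph{stability} is a linear map $\zeta$ from $\Q I$ to a totally ordered $\Q$-vector space. We order tuples, and the space $\Q I$ itself, lexicographically. By induction on $|u|$, each series factors uniquely as
\[
 g=g_+^\zeta\,g_0^\zeta\,g_-^\zeta ,
\]
where $\zeta$ is positive, zero and negative on the respective supports. The factors are supported in the monoid generated by the support of $g$, and $(g_0^\zeta)_0^{\zeta'}=g_0^{(\zeta,\zeta')}$. If $\log g$ lies in a Lie subalgebra spanned by monomials, then the same induction and the Baker--Campbell--Hausdorff formula show that the logarithms of the factors do too. Restriction to a subalphabet is a ring homomorphism and commutes with factorization.

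By (\ref{eq:torus}), for every $X$ we have
\begin{equation}\label{eq:comm}
 [z^\gamma](z^uX-Xz^u)=0\qquad\text{if }\omega(u,\gamma)=0 .
\end{equation}
Hence $[z^\gamma]\log$ is additive on the group of series supported in $\ker\omega_\gamma$. In particular,
\begin{equation}\label{eq:refine}
 [z^\gamma]\log g=[z^\gamma]\log g_0^\zeta
 \qquad\text{if $g$ is supported in $\ker\omega_\gamma$ and $\zeta(\gamma)=0$.}
\end{equation}
For $\gamma\neq0$ define
\[
 c_\gamma(g)=[z^\gamma]\log g_0^{\omega_\gamma}.
\]
This equals $[z^\gamma]g$ plus an expression in the coefficients of smaller vectors. So the elements $c_\gamma(g)$, $0\neq\gamma\in\N I$, determine $g$ and may be prescribed arbitrarily.

\begin{lem}\label{l:basic}
\begin{enumerate}
\item[(i)] Let $\varphi:\Z I'\to\Z I$ preserve the forms and send letters to nonzero vectors of $\N I$, finitely many to each. Then the substitution $z^u\mapsto z^{\varphi(u)}$ satisfies $c_\gamma(\varphi g)=\sum_{\varphi(\beta)=\gamma}c_\beta(g)$.
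\item[(ii)] Let $I=I_1\sqcup I_2$ with $\omega(\be_i,\be_j)\ge0$ for $i\in I_1$, $j\in I_2$. If $g_1,g_2$ are series on $I_1,I_2$, then $c_\gamma(g_1g_2)=c_\gamma(g_1)+c_\gamma(g_2)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The substitution carries the factorization for $\omega_\gamma\circ\varphi$ to that for $\omega_\gamma$, and $\omega_\gamma\circ\varphi=\omega_\beta$ whenever $\varphi(\beta)=\gamma$.

(ii) Write $u=u_1+u_2$ according to $I_1\sqcup I_2$, and restrict to the letters occurring in $\gamma$. If $\omega(\gamma_1,\gamma_2)=0$, then the remaining letters of $I_1$ commute with those of $I_2$, and the claim follows. Otherwise $\zeta=\omega_\gamma$ satisfies $\zeta(\gamma_1)>0$. The middle factor of $g_1g_2$ is that of $(g_1)_0^\zeta(g_1)_-^\zeta g_2$, and so it is supported in the monoid $\{u\mid\zeta(u_1)\le0\}$. This monoid does not contain $\gamma$, and both sides vanish.
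\end{proof}

\subsection{Trees and flow trees}

The \emph{quantum dilogarithm}
\[
 \E(t)=\exp\sum_{k\ge1}\frac{(-1)^{k-1}t^k}{k(v^k-v^{-k})}
\]
satisfies $\E(v^2t)=(1+vt)\E(t)$. For $\kappa=\omega(u,p)$, this and the quantum binomial theorem give
\begin{equation}\label{eq:conj}
 \sum_{k=0}^{|\kappa|}\begin{bmatrix}|\kappa|\\k\end{bmatrix}z^{p+ku}=
 \begin{cases}
 \E(z^u)\,z^p\,\E(z^u)^{-1}&\text{if }\kappa\ge0,\\
 \E(z^u)^{-1}z^p\,\E(z^u)&\text{if }\kappa\le0,
 \end{cases}
\end{equation}
where the Gaussian coefficients are symmetric in $v,v^{-1}$. We also use the pentagon identity \cite{FK}:
\begin{equation}\label{eq:pentagon}
 \E(z^u)\E(z^{u'})=\E(z^{u'})\E(z^{u+u'})\E(z^u)\qquad\text{if }\omega(u,u')=1 .
\end{equation}

\begin{defn}\label{d:tree}
A \emph{tree} $T$ is either a leaf, or consists of
\begin{enumerate}
\item trees $T_1,\dots,T_r$ with $r\ge2$, its \emph{children};
\item a vector $\alpha\in\Z_{>0}^r$ of \emph{multiplicities} with greatest common divisor $1$;
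\item an alternating integer form $\omega$ on $\Z^r$ with $\omega(\be_i,\be_j)\ge0$ for $i<j$.
\end{enumerate}
A leaf has size $1$, and otherwise $\size(T)=\sum_i\alpha_i\size(T_i)$. For a leaf put $A_T(t)=\E(t)$. Otherwise let $\zeta_T(u)=(\omega(\alpha,u),\,|\alpha|u-|u|\alpha)$, a stability with kernel $\Q\alpha$, and define $A_T(t)$ by
\[
 A_T(z^\alpha)=\big(A_{T_1}(z^{\be_1})\cdots A_{T_r}(z^{\be_r})\big)_0^{\zeta_T}.
\]
The \emph{value} of $T$ is $\Omega(T)=(v-v^{-1})[t^1]A_T(t)$.
\end{defn}

Suppose that each letter $i$ of an alphabet carries a tree $U(i)$. When no trees are specified, all are leaves. The \emph{canonical series} of the alphabet is the series $g$ for which
\[
 c_\gamma(g)=\sum_i[z^\gamma]\log A_{U(i)}(z^{\be_i})\qquad\text{for all }\gamma .
\]

\begin{defn}\label{d:flow}
\emph{Flow trees} $S$ on $I$, and their \emph{charges} $\gamma(S)\in\N I$, are defined as follows. A letter $i$ is a flow tree of charge $\be_i$. Suppose that $S_1,\dots,S_r$ are distinct flow trees whose charges span a plane on which $\omega\ne0$, and that $\alpha\in\Z_{>0}^r$ has greatest common divisor $1$. Then
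\[
 S=[\alpha_1S_1,\dots,\alpha_rS_r]
\]
is a flow tree of charge $\sum_i\alpha_i\gamma(S_i)$. The $S_i$ are listed so that $\omega(\gamma(S_i),\gamma(S_j))\ge0$ for $i<j$, and ties are broken by the lexicographic order of bracketed words. These pairings, the vector $\alpha$, and the children $U(S_i)$ define a tree $U(S)$.

A flow tree $S$ is \emph{admissible} at a stability $\zeta$ if $\zeta(\gamma(S))=0$, and either $S$ is a letter, or there is a $t>0$ in the target of $\zeta$ such that all $S_i$ are admissible at $\zeta+t\,\omega_{\gamma(S)}$.
\end{defn}

There are finitely many flow trees of each charge. The element $t$ is determined by $S$ and $\zeta$: it equals $-\zeta(\gamma(S_i))/\omega(\gamma(S_i),\gamma(S))$ for any $i$ making the denominator nonzero. Abbreviate $A_{U(S)}(z^{\gamma(S)})$ to $A_S$.

\begin{prop}\label{p:flow}
Let $g$ be the canonical series, let $0\ne\gamma\in\N I$, and let $\ker\zeta=\Q\gamma$. Then
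\[
 [z^\gamma]\log g_0^\zeta=\sum_S[z^\gamma]\log A_S ,
\]
where $S$ varies over the flow trees admissible at $\zeta$.
\end{prop}
\begin{proof}
Assume only that $\ker\zeta\cap\ker\omega_\gamma=\Q\gamma$. We show by induction on $|\gamma|$ that the sum equals $[z^\gamma]\log g_0^{(\zeta,\omega_\gamma)}$. We may discard all $z^u$ except those with $0\le u\le\gamma$ coordinatewise. Then $z^\gamma$ is central.

Put $\zeta_t=\zeta+t\omega_\gamma$ and $t_0=0$. Let $t_1<\dots<t_k$ be the positive $t$ for which $\zeta_t$ vanishes on some such $u$ with $\omega_\gamma(u)\ne0$. On the vectors $u$, the stabilities $(\zeta_{t_{j-1}},\omega_\gamma)$ and $(\zeta_{t_j},-\omega_\gamma)$ have the same signs, and so do $(\zeta_{t_k},\omega_\gamma)$ and $(\omega_\gamma,\zeta)$. By (\ref{eq:refine}) we obtain
\[
 [z^\gamma]\log g_0^{(\zeta,\omega_\gamma)}=c_\gamma(g)+\sum_{j=1}^k\Delta_\gamma\big(g_0^{\zeta_{t_j}}\big),
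 \qquad
 \Delta_\gamma(G):=[z^\gamma]\log G_0^{-\omega_\gamma}-c_\gamma(G).
\]
The term $c_\gamma(g)$ is the contribution of the letters.

Fix $j$, and put $\zeta'=\zeta_{t_j}$ and $G=g_0^{\zeta'}$. Since $\ker\zeta'\cap\ker\omega_\gamma=\Q\gamma$, the kernel of $\zeta'$ is a plane on which $\omega\ne0$. Factor $G$ into series supported on the rays of this plane, with the ray of $u$ before that of $u'$ when $\omega(u,u')>0$. The factor on the ray of $u$ is $G_0^{\omega_u}$, and the induction hypothesis applies to $\zeta'$ and each $u\neq\gamma$. So, up to a central factor $\exp(cz^\gamma)$ which does not affect $\Delta_\gamma$, the series $G$ is the ordered product of the $A_S$ over the finite set $\mathcal S$ of flow trees admissible at $\zeta'$ with $\gamma(S)\le\gamma$.

Regard $\mathcal S$ as an alphabet, with the form pulled back along $\be_S\mapsto\gamma(S)$, and let $G'$ be the ordered product of the $A_{U(S)}(z^{\be_S})$. As in Lemma~\ref{l:basic}(i), $\Delta_\gamma(G)$ is the sum of $\Delta_\beta(G')$ over the $\beta\in\N\mathcal S$ which map to $\gamma$. If the flow trees occurring in $\beta$ have parallel charges, then $\Delta_\beta(G')=0$. Otherwise $c_\beta(G')=0$ by Lemma~\ref{l:basic}(ii). Write $\beta=d\alpha$ with $\alpha$ primitive, and let $S$ be the flow tree which has the multiplicities $\alpha$. Then $\Delta_\beta(G')=[t^d]\log A_{U(S)}(t)$ by (\ref{eq:refine}) and Definition~\ref{d:tree}. The flow trees $S$ obtained in this way are exactly those which are admissible at $\zeta$ with $t=t_j$ and whose charge divides $\gamma$.
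\end{proof}

\subsection{Mutation}

Let $I$ be finite, with every letter carrying a leaf. Fix $k\in I$, and put $y=z^{\be_k}$ and $\kappa(u)=\omega(\be_k,u)$. \emph{Mutation} at $k$ replaces the basis of $\Z I$ by
\[
 \be'_k=-\be_k,\qquad \be'_i=\be_i+\max(0,-\kappa(\be_i))\,\be_k\quad(i\ne k).
\]

\begin{prop}\label{p:mutation}
The canonical series $g,g'$ of the two bases satisfy $g=\E(y)h$ and $g'=h\,\E(y^{-1})$ for one and the same series $h$.
\end{prop}
\begin{proof}
Write $g=\E(y)h=f\,\E(y)$ and $g'=h'\,\E(y^{-1})=\E(y^{-1})f'$. Grade $\Z I$ by $\sum_{i\ne k}u_i$, which is the same in both bases. Then $h,f,h',f'$ equal $1$ in degree $0$. The shear $\Sigma(u)=u+\kappa(u)\be_k$ preserves $\omega$. Let $B$ be the linear operator sending $z^p$ to the left side of (\ref{eq:conj}), with $u=\be_k$. On each coset of $\Z\be_k$ the function $\kappa$ is constant, and (\ref{eq:conj}) gives
\begin{equation}\label{eq:cosets}
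 f=Bh,\quad \Sigma f'=Bh'\quad\text{if }\kappa\ge0;
 \qquad
 h=Bf,\quad h'=B\Sigma f'\quad\text{if }\kappa<0 .
\end{equation}

We prove $h=h'$ and $f=\Sigma f'$ by induction on the degree. Let $\gamma$ lie in a coset of positive degree. If $\kappa\ge0$, then $\omega_\gamma(\be_k)\ge0$, so $c_\gamma(h)=c_\gamma(g)$ and $c_\gamma(h')=c_\gamma(g')$. (For $\kappa=0$ use (\ref{eq:comm}).) These are equal, because $\be_i'=\be_i$ when $\kappa(\be_i)\ge0$. Since $h,h'$ agree in lower degrees, they agree on the coset. If $\kappa<0$, then similarly $c_\gamma(f)=c_\gamma(g)$ and $c_\gamma(\Sigma f')=c_{\Sigma^{-1}\gamma}(g')$. These are equal, because $\Sigma\be'_i=\be_i$ when $\kappa(\be_i)<0$, and so $f$ and $\Sigma f'$ agree on the coset. In either case the other equality follows from (\ref{eq:cosets}).
\end{proof}

\section{Ladders and the trace evaluation theorem}\label{s:ladders}

\subsection{Ladders and traces}

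A \emph{ladder} consists of $n\ge2$ horizontal circles on a cylinder, called \emph{wires}, and finitely many vertical \emph{rungs} at distinct horizontal coordinates. Wires are numbered from the bottom and directed to the right. A rung of \emph{level} $a$ joins wires $a$ and $a+1$, and is either \emph{rising} or \emph{falling}. We require rungs of both kinds on each level. The \emph{faces} of level $a$ are the regions between consecutive rungs of that level. Let $I$ be the set of faces, ordered by level and then from left to right, starting at a fixed vertical line called the \emph{cut}.

Let $L$ be the group of \emph{circulations}, that is, integer flows on the edges which are conserved at each vertex. The \emph{height} of a circulation in a region is its total flow along the wires above a point of that region. The height below wire $1$ is the \emph{degree}. The degree and the heights of the faces are coordinates on $L$, so $\Z I$ is the group of circulations of degree $0$. For $\mu\in\Z^n$, let $p_\mu$ have flow $\mu_a$ along wire $a$ and no flow on rungs.

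For a rung $x$, let $\mathsf l,\mathsf r,\mathsf b,\mathsf t$ be the heights to its left, to its right, below it and above it. The flow $\varphi_x$ through $x$ is $\mathsf r-\mathsf l$ if $x$ rises and $\mathsf l-\mathsf r$ if $x$ falls. Put $\psi_x=\mathsf b+\mathsf t-\mathsf l-\mathsf r$ and
\[
 \omega=\frac12\sum_x\varphi_x\wedge\psi_x,
 \qquad\text{where }(\varphi\wedge\psi)(p,p')=\varphi(p)\psi(p')-\psi(p)\varphi(p').
\]
This form is integral. Indeed, modulo $2$ the summand is $(\mathsf l+\mathsf r)\wedge(\mathsf b+\mathsf t)$, which has one term for each end of a wire edge at $x$, and the two ends of an edge give the same term. We multiply monomials $z^p$, $p\in L$, by (\ref{eq:torus}).

Call a circulation \emph{simple} if all its flows are $0$ or $1$. Let $\hat e_k$ be the sum of $z^p$ over the simple circulations of degree $k$. Then $[z^p]\hat e_{k_1}\cdots\hat e_{k_r}$ is a weighted count of the decompositions of $p$ into simple circulations of \emph{colors} $1,\dots,r$. A color which uses the rung $x$ has $\psi_x=0$. For any other color, $\psi_x$ is its flow on the lower wire minus its flow on the upper wire. So the weight is a product of the following factors.
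\begin{equation}\label{eq:local}
\parbox{0.86\textwidth}{At each rung, a color $i$ which uses the rung and a color $j$ which stays on the lower wire contribute $v^{1/2}$ if $i<j$ and $v^{-1/2}$ if $i>j$. A color $j$ which stays on the upper wire contributes the reciprocal.}
\end{equation}

We associate a ladder and a circulation $p_D$ to the product (\ref{eq:D}). Begin at the cut with flow $1$ on each wire. For each interval $J_i=[a,b]$ in turn, place falling rungs of levels $b-1,\dots,a$ with flows $1,\dots,b-a$, and then rising rungs of levels $a,\dots,b-1$ with flows $b-a,\dots,1$. On each unused level, add a falling and a rising rung with flow $0$.

The next statement is essentially known; compare \cite{GK,CKM,KLS}.

\begin{prop}\label{p:trace}
The $\hat e_k$ commute, so that $e_k\mapsto\hat e_k$ extends to a ring homomorphism $f\mapsto\hat f$ on symmetric functions. For the ladder of $D$ and $\lambda\vdash n$ we have
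\[
 \phi_q^\lambda(D)=v^{\ell(D)}[z^{p_D}]\hat m_\lambda .
\]
\end{prop}
\begin{proof}
Let $\Lambda^k$ be the $k$th fundamental module of $U_v(\mathfrak{gl}_n)$, over $\Q(v^{1/2})$. It has a basis of $k$-subsets of $[n]$, in which $F_a$ replaces $a$ by $a+1$ and $E_a$ does the reverse. Use the coproduct $X\mapsto X\otimes K_a^{1/2}+K_a^{-1/2}\otimes X$ for $X=E_a,F_a$. On a tensor product of the $\Lambda^k$, the operator $X^d$ moves $d$ distinct factors, and the sum over the orders of doing so contributes $[d]!$. So the divided power $X^{(d)}$ has the matrix entries (\ref{eq:local}).

Let $p$ have nonnegative flows, and let $\mu$ list its flows at the cut. Assign $F_a^{(d)}$ or $E_a^{(d)}$ to a rising or falling rung of level $a$ and flow $d$. Then $[z^p]\hat e_{k_1}\cdots\hat e_{k_r}$ is the trace of the composite of these operators on the $\mu$-weight space of $\Lambda^{k_1}\otimes\dots\otimes\Lambda^{k_r}$. The isomorphism class of this module does not depend on the order of the factors, so the $\hat e_k$ commute. By linearity, $[z^p]\hat s_\lambda$ is the trace on the $\mu$-weight space of the irreducible module $V_\lambda$.

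The $(1^n)$-weight space of $(\Lambda^1)^{\otimes n}$ has a basis of permutations $w$, where $w_a$ is the color on wire $a$. Let $\operatorname{inv}_J$ count inversions among the positions in $J$. By (\ref{eq:local}), the rungs for $J$, multiplied by $v^{\binom{|J|}2}$, send $w$ to $\sum_{w'}v^{\operatorname{inv}_J(w)+\operatorname{inv}_J(w')}w'$, where $w'$ varies over the rearrangements of $w$ in those positions. This is right multiplication by $\wC_J$ in the basis $v^{-\operatorname{inv}(w)}T_w$. Thus the $(1^n)$-weight space of the summand $V_\lambda$ is an $H_n(q)$-module. At $v=1$ its character is $\chi^\lambda$, by Schur--Weyl duality, and so its character is $\chi_q^\lambda$. Hence $\chi_q^\lambda(D)=v^{\ell(D)}[z^{p_D}]\hat s_\lambda$, and the claim follows by linearity.
\end{proof}

\subsection{The twist of a ladder}

Let $g$ be the canonical series of the alphabet of faces. For $p\in L$ and a finite linear combination $F$ of monomials, define
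\[
 b_p(F)=[z^p]\,(g_+^{\omega_p})^{-1}F\,g_+^{\omega_p}.
\]
By (\ref{eq:comm}), this does not change if $g_+^{\omega_p}$ is multiplied on the right by a series supported in $\ker\omega_p$.

Consider a rising and a falling rung $x,x'$ which are consecutive among all rungs, and exchange them. If their levels differ, keep all heights. Then $\omega$ and the $\hat e_k$ do not change. This needs checking only for adjacent levels. In that case both rungs enter, or both leave, the common wire, so simple circulations remain simple. Also $2\omega$ changes by $\pm(\varphi_x\wedge\varphi_{x'}+\varphi_{x'}\wedge\varphi_x)=0$.

If the levels agree, the two rungs enclose a square face $k$. Let $\mathsf c$ be its height, and now let $\mathsf l,\mathsf r,\mathsf b,\mathsf t$ be the heights around the square. Put $(P,Q)=(\mathsf b+\mathsf t,\,\mathsf l+\mathsf r)$ if the rising rung comes first, and $(P,Q)=(\mathsf l+\mathsf r,\,\mathsf b+\mathsf t)$ otherwise. Primes will refer to the ladder after the exchange.

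\begin{lem}\label{l:square}
We have $\omega(\be_k,\cdot)=P-Q$. Identify $L$ with $L'$ by $\mathsf c'=Q-\mathsf c$, keeping all other heights. Then $\omega'=\omega$, the new basis is the mutation at $k$, and
\[
 \hat f=\E(z^{\be_k})\,\hat f'\,\E(z^{\be_k})^{-1}
\]
for every symmetric function $f$. Moreover $b_p(\hat f)=b'_{p'}(\hat f')$, where $p'$ is obtained from $p$ by the rule $\mathsf c'=\min(P,Q)-\mathsf c$.
\end{lem}
\begin{proof}
The two rungs contribute $\mathsf c\wedge(P-Q)+\frac12P\wedge Q$ to $\omega$, and no other rung involves $\mathsf c$. This expression is unchanged when we swap $P,Q$ and replace $\mathsf c$ by $Q-\mathsf c$. The new basis consists of $-\be_k$ and the vectors $\be_i+Q(\be_i)\be_k$. This is the mutation, since $P$ and $Q$ involve different faces.

To compare $\hat e_d$ and $\hat e'_d$, fix the heights other than $\mathsf c$ so that the flows outside the square are $0$ or $1$, and subtract $\mathsf t$ from all heights. If $\mathsf b\in\{0,2\}$, then $\mathsf l=\mathsf r=\mathsf c=\mathsf c'=\mathsf b/2$ is forced. If $\mathsf b=1$, then $\mathsf l,\mathsf r\in\{0,1\}$. The central height then ranges over $[\max(\mathsf l,\mathsf r),1]$ when the rising rung comes first, and over $[0,\min(\mathsf l,\mathsf r)]$ otherwise. So the contributions to $(\hat e_d,\hat e'_d)$ have the form
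\[
 (z^p+z^{p+\be_k},\,z^p),\qquad(z^p,\,z^p),\qquad(z^p,\,z^p+z^{p+\be_k})
\]
when $P-Q$ is $1$, $0$, $-1$, respectively. The conjugation formula follows from (\ref{eq:conj}).

The last claim is symmetric in the two ladders, so assume $P(p)\ge Q(p)$. Then $p'$ is identified with $p$, and $\omega_p(\be_k)\ge0$. Factoring with respect to $\omega_p$, we get $g_+g_0=\E(z^{\be_k})h_+h_0$ and $g'_+=h_+$ from Proposition~\ref{p:mutation}. Therefore $b_p(\hat f)=[z^p](h_+h_0)^{-1}\hat f'h_+h_0=b'_p(\hat f')$.
\end{proof}

Now rotate all rising rungs once around the cylinder to the right, holding the falling rungs still. This \emph{twist} exchanges each rising rung with each falling rung exactly once, and restores the ladder.

\begin{prop}\label{p:twist}
Let $\lambda$ be a partition with at most $n$ parts. Then $b_p(\hat m_\lambda)$ is $1$ if $p=p_\lambda$, and is $0$ otherwise.
\end{prop}
\begin{proof}
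Let $\nu_a$ be the number of rungs of level $a$, and let $H_a(p)$ be the sum of the heights of $p$ on that level. Let $R_a(p)$ be the total flow through its rising rungs, which is also the total flow through its falling rungs.

Applying $\mathsf c'=\min(P,Q)-\mathsf c$ along the twist defines a bijection of $L$ which preserves $b_p(\hat m_\lambda)$. At each square, both rung flows increase by $\varepsilon=\max(0,Q-P)$, and the central height decreases by $\varepsilon$ plus the sum of the two old flows. So the orbit $(p^j)_{j\in\Z}$ of $p$ satisfies
\begin{equation}\label{eq:concave}
 \nu_aR_a(p^j)\le H_a(p^j)-H_a(p^{j+1})\le\nu_aR_a(p^{j+1}).
\end{equation}
Call $p$ \emph{steady} if all $R_a(p)$ vanish and $\varepsilon=0$ at every square of the twist. Suppose that $b_p(\hat m_\lambda)\ne0$. Every monomial of $\hat m_\lambda$ and of $g$ has nonnegative heights, so every $p^j$ does too. By (\ref{eq:concave}), $j\mapsto H_a(p^j)$ is then a concave function on $\Z$ which is bounded below. It is therefore constant, all $R_a(p^j)$ vanish, and $p$ is steady.

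It remains to treat steady $p$. Let $\tau$ be the composite along the twist of the linear identifications in Lemma~\ref{l:square}. It preserves $\omega$, the degree and the rung flows, and it lowers $H_a$ by $\nu_aR_a$. Hence it lowers each height of level $a$ by $R_a$. Put $\rho=p_{(n,\dots,2,1)}$ and $\zeta=(\omega_p,\omega_\rho)$. This stability is $\tau$-invariant. It is positive on the square face at each step, because $P-Q$ is nonnegative on $p$ and equals $1$ on $\rho$.

By Proposition~\ref{p:mutation}, each such step gives $g_+^\zeta=\E(z^{\be_k})(g')_+^\zeta$. So the monoid generated by the support of the positive factor can only shrink along the twist. If $M$ is this monoid at the start, then $\tau^{-1}M\subseteq M\subseteq\N I$. Since $\tau^{-j}$ raises the heights of level $a$ by $jR_a$, it follows that $R_a\ge0$ on $M$.

We also have $R_a\ge0$ on the monomials of $\hat m_\lambda$. Therefore only monomials on which all $R_a$ vanish contribute to $b_p(\hat m_\lambda)=[z^p](g_+^\zeta)^{-1}\hat m_\lambda g_+^\zeta$. That part of $\hat e_k$ is the $k$th elementary symmetric function of the $n$ commuting monomials of the wires. So that part of $\hat m_\lambda$ is $\sum_\mu z^{p_\mu}$, summed over the rearrangements $\mu\in\N^n$ of $\lambda$. It commutes with the remaining monomials of $g_+^\zeta$, because
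\[
 \omega(u,p_\mu)=\sum_aR_a(u)(\mu_a-\mu_{a+1}).
\]
Thus $b_p(\hat m_\lambda)=[z^p]\sum_\mu z^{p_\mu}$. Finally, $p_\mu$ is steady exactly when $\mu$ is weakly decreasing.
\end{proof}

Fix a nonempty $\lambda$ as above and $p\in L$. Adjoin to $I$ a last letter $*$, and extend $\omega$ by identifying $\be_*$ with $p_\lambda$. If $p-p_\lambda\in\N I$, define a $\Q I$-valued stability by
\begin{equation}\label{eq:start}
 \zeta(\be_i)=-\be_i\quad(i\in I),\qquad\zeta(\be_*)=p-p_\lambda .
\end{equation}
Let $\mathcal F_\lambda(p)$ be the set of flow trees of charge $\be_*+(p-p_\lambda)$ which are admissible at $\zeta$. If $p-p_\lambda\notin\N I$, let $\mathcal F_\lambda(p)$ be empty.

\begin{thm}\label{t:trees}
We have $[z^p]\hat m_\lambda=\sum_{S\in\mathcal F_\lambda(p)}\Omega(U(S))$.
\end{thm}
\begin{proof}
If $p'$ is a coordinatewise minimal exponent of $\hat m_\lambda$, then $b_{p'}(\hat m_\lambda)=[z^{p'}]\hat m_\lambda\ne0$, and so $p'=p_\lambda$. Hence all exponents of $\hat m_\lambda$ lie in $p_\lambda+\N I$. Work on the enlarged alphabet, modulo monomials in which $*$ occurs at least twice, and put
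\[
 G=\Big(1+\frac{\hat m_\lambda}{v-v^{-1}}\Big)g .
\]
For any stability, split $X=g_+^{-1}\hat m_\lambda g_+/(v-v^{-1})$ by sign as $X_++X_0+X_-$. Then
\[
 G=g_+(1+X_+)\cdot(1+X_0)g_0\cdot(1+g_0^{-1}X_-g_0)g_-,
\]
so that $G_0=(1+X_0)g_0$. By (\ref{eq:comm}), $c_{p'}(G)=b_{p'}(\hat m_\lambda)/(v-v^{-1})$ for all $p'\in p_\lambda+\N I$. Proposition~\ref{p:twist} now shows that $G$ is the canonical series of the enlarged alphabet.

For the stability (\ref{eq:start}) we have $g_+=g_0=1$, and so $[z^p]\log G_0^\zeta=[z^p]\hat m_\lambda/(v-v^{-1})$. The kernel of $\zeta$ is spanned by the primitive vector $\be_*+(p-p_\lambda)$. Apply Proposition~\ref{p:flow}.
\end{proof}

\section{Unfolding and the combinatorics of trees}\label{s:unfold}

We now need a subtraction-free formula for $\Omega(T)$. When a multiplicity exceeds $1$, this value depends on the higher coefficients of the series $A_{T_i}$. So we cannot evaluate the children separately, and we will transform the whole tree instead.

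\subsection{Covers}

A \emph{cover} of an alphabet $(I,\omega)$ is an alphabet $(K,\tw)$ with an automorphism $\sigma$, a function $\pos:K\to\Z$ satisfying $\pos(\sigma j)=\pos(j)+1$, and a $\sigma$-invariant linear map $u\mapsto\bar u$ from $\Z K$ to $\Z I$. We require that letters map to nonzero vectors of $\N I$, with finitely many $\sigma$-orbits over each vector, and that
\[
 \sum_{r\in\Z}\tw(u,\sigma^ru')=\omega(\bar u,\bar u'),
\]
with finitely many nonzero terms. Define the \emph{index} and a linear map $\pi$ by
\begin{equation}\label{eq:ind}
 \ind(u)=\sum_{r>0}\tw(u,\sigma^ru),\qquad\pi(z^u)=v^{\ind(u)}z^{\bar u}.
\end{equation}

Call two letters \emph{adjacent} if their pairing is nonzero, and call $u\in\N K$ \emph{connected} if the letters occurring in it form a connected graph. By induction, the charge of a flow tree is connected. The connected monomials span a Lie algebra. So the $\sigma$-invariant series whose logarithms involve only connected monomials form a group $\mathcal G$, which is closed under factorization by $\sigma$-invariant stabilities. If $U(\sigma j)=U(j)$ for all letters $j$, then the canonical series lies in $\mathcal G$. Indeed, by Lemma~\ref{l:basic}(ii), its restriction to a disconnected set of letters is a product of commuting series, one for each component.

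For $P\subseteq\Z$, let $G_P$ be the restriction of $G$ to the letters with position in $P$.

\begin{lem}\label{l:push}
The formula $\Pi(G)=\pi(G_{<0}^{-1}G_{\le0})$ defines a homomorphism from $\mathcal G$ to the group of series on $I$. For a stability $\zeta$ on $I$, also regarded as a stability on $K$, we have $\Pi(G_0^\zeta)=\Pi(G)_0^\zeta$.
\end{lem}
\begin{proof}
Put $\omega_r=\tw(u,\sigma^ru')$. By (\ref{eq:ind}), the elements $\pi(z^uz^{u'})$ and $\pi(z^{u'}z^u)$ are $v^{\ind(u)+\ind(u')}z^{\bar u+\bar u'}$ times $v$ to the respective powers
\[
 \sum_{r\ge0}\omega_r-\sum_{r<0}\omega_r,
 \qquad
 \sum_{r>0}\omega_r-\sum_{r\le0}\omega_r .
\]
Hence finite sums $X,Y$ satisfy
\begin{equation}\label{eq:kms}
 \pi(XY)=\pi(\sigma^{-1}(Y)X),
 \qquad
 \pi(\sigma^{-l}(Y)X)=\pi(X)\pi(Y)\quad\text{for }l\gg0 .
\end{equation}

Fix $d$ and discard all $z^u$ with $|\bar u|>d$. Finitely many orbits of letters remain, so the positions of adjacent letters differ by at most some constant $R$. Let $s\in P$. The logarithms of $G_{P\smallsetminus s}^{-1}G_P$ and $G_PG_{P\smallsetminus s}^{-1}$ involve only connected monomials, and they vanish when the letters of position $s$ are deleted. So these two series involve only positions within $dR$ of $s$. In particular $\Pi$ is well defined. Likewise $G_P^{-1}XG_P$ involves only positions within $dR$ of those in $X$. Since restriction is a homomorphism, removing more distant positions from $P$ changes none of these expressions.

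For $l\gg0$ we therefore obtain from (\ref{eq:kms})
\[
 \pi(G_{<0}^{-1}XG_{\le0})
 =\pi\big(G_{[-l,-1]}^{-1}XG_{[-l,0]}\big)
 =\pi\big(G_{[-l-1,-1]}G_{[-l,-1]}^{-1}X\big)
 =\pi(X)\pi(Y),
\]
where $Y=G_{\ge0}G_{>0}^{-1}$, because $G_{[-l-1,-1]}G_{[-l,-1]}^{-1}=\sigma^{-l-1}(Y)$. Taking $X=1$ gives $\pi(Y)=\Pi(G)$. Taking $X=H_{<0}^{-1}H_{\le0}$ then gives $\Pi(HG)=\Pi(H)\Pi(G)$. The last claim follows from uniqueness of factorization, since $\zeta$ is positive, zero and negative on the supports of $\Pi(G_+^\zeta)$, $\Pi(G_0^\zeta)$ and $\Pi(G_-^\zeta)$.
\end{proof}

\subsection{The unfolding of a tree}

\begin{defn}\label{d:unfold}
The \emph{unfolding} of a tree $T$ is an alphabet $K(T)$ with a form $\tw$ and an automorphism $\sigma$. Each letter $j$ has a position, a degree, and a tree $U(j)$.

If $T$ is a leaf, then $K(T)=\Z$, $\tw=0$ and $\sigma j=j+1$. The letter $j$ has position $j$ and degree $1$, and $U(j)$ is a leaf.

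Otherwise let $T_1,\dots,T_r$, $\alpha$, $\omega$ and $\zeta_T$ be as in Definition~\ref{d:tree}, and proceed in two steps.
\begin{enumerate}
\item Form the ordered disjoint union $K$ of $K(T_1),\dots,K(T_r)$, keeping the form on each part. For $j\in K(T_i)$ and $j'\in K(T_{i'})$ with $i<i'$, put
\[
 \tw(\be_j,\be_{j'})=
 \begin{cases}
 1&\text{if }0\le\pos(j')-\pos(j)<\deg(j)\deg(j')\,\omega(\be_i,\be_{i'}),\\
 0&\text{otherwise.}
 \end{cases}
\]
For $j\in K(T_i)$ put $\bar\be_j=\deg(j)\be_i$.
\item The letters of $K(T)$ are the flow trees $S$ on $K$ whose charge $\gamma$ satisfies $\bar\gamma=d\alpha$ for some $d\ge1$, and which are admissible at the stability
\begin{equation}\label{eq:zetagamma}
 u\mapsto\big(\zeta_T(\bar u),\ \tw(u,\gamma),\ |\gamma|u-|u|\gamma\big).
\end{equation}
Such a letter has degree $d$ and carries the tree $U(S)$. Its position is the greatest position of a letter in $\gamma$. The pairing of two letters of $K(T)$ is the pairing of their charges. They are ordered lexicographically as bracketed words, and $\sigma$ acts on them letter by letter.
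\end{enumerate}
\end{defn}

By induction, $K$ is a cover of $([r],\omega)$, and $K(T)$ is a cover of a one-letter alphabet by means of the degree. Here $K(T)$ has finitely many orbits in each degree because charges are connected. Induction also gives
\begin{equation}\label{eq:size}
 \size U(j)=\deg(j)\size(T).
\end{equation}
Let $K_1(T)$ be the finite set of letters of degree $1$ and position $0$, and write $\ind(j)$ for $\ind(\be_j)$.

For example, let $T$ have two leaves as children, with $\alpha=(1,1)$ and pairing $l$. Then $K$ has letters $x_p,y_p$ for $p\in\Z$, and $K_1(T)$ consists of the flow trees $[x_{-i},y_0]$ for $0\le i<l$. The index of $[x_{-i},y_0]$ is $l-1-2i$.

\begin{prop}\label{p:unfold}
The canonical series $G(T)$ of $K(T)$ satisfies $\Pi(G(T))=A_T$. Consequently
\begin{equation}\label{eq:rec}
 \Omega(T)=\sum_{j\in K_1(T)}v^{\ind(j)}\,\Omega(U(j)).
\end{equation}
\end{prop}
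\begin{proof}
For a leaf, $G(T)=\prod_j\E(z^{\be_j})$ and the claim is clear. Otherwise let $G$ be the canonical series of $K$. By Lemma~\ref{l:basic}(ii) we have $G=G(T_1)\cdots G(T_r)$. So Lemma~\ref{l:push} and induction give $\Pi(G)=A_{T_1}(z^{\be_1})\cdots A_{T_r}(z^{\be_r})$, and the middle factor $H=G_0^{\zeta_T}$ satisfies $\Pi(H)=A_T(z^\alpha)$.

We have $c_\gamma(H)=0$ unless $\bar\gamma$ is a multiple of $\alpha$. In that case let $\zeta$ be the stability (\ref{eq:zetagamma}), whose kernel is $\Q\gamma$. By (\ref{eq:refine}) and Proposition~\ref{p:flow},
\[
 c_\gamma(H)=[z^\gamma]\log G_0^\zeta=\sum_{S\in K(T)}[z^\gamma]\log A_S .
\]
Here we use the fact that rescaling $\gamma$ multiplies components of (\ref{eq:zetagamma}) by positive constants, which does not affect admissibility.

By Lemma~\ref{l:basic}(i), it follows that $H$ is the image of $G(T)$ under $\be_S\mapsto\gamma(S)$. This substitution preserves the index. It commutes with restriction to positions $\le0$ and to positions $<0$, by the definition of $\pos(S)$. Hence $\Pi(G(T))=A_T$. Comparing linear terms gives (\ref{eq:rec}).
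\end{proof}

\subsection{Reductions}

A \emph{cherry} is a vertex which has exactly two children, both leaves, with pairing $1$. To \emph{prune} a tree, repeatedly replace cherries having multiplicities $(1,1)$ by leaves. Pruning \emph{fails} if a cherry with other multiplicities remains.

By (\ref{eq:pentagon}), a cherry has $A_T=\E$ if its multiplicities are $(1,1)$, and $A_T=1$ otherwise. If a child has series $1$ then so does its parent, because all multiplicities are positive. So pruning preserves $\Omega$, and $\Omega(T)=0$ when pruning fails.

\begin{defn}\label{d:red}
A \emph{reduction} of $T$ is a sequence $(j_1,\dots,j_k)$, $k\ge0$, produced as follows. Prune $T$ to obtain $T^0$. If $T^{i-1}$ is a leaf, stop. Otherwise choose $j_i\in K_1(T^{i-1})$ and prune $U(j_i)$ to obtain $T^i$. No pruning may fail. The \emph{index} of the reduction is $\ind(j_1)+\dots+\ind(j_k)$.
\end{defn}

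\begin{thm}\label{t:red}
Let $T$ be a tree of size $s$. The process in Definition~\ref{d:red} stops or fails within $2s^2$ steps, and $\Omega(T)$ is the sum of $v^{\ind}$ over all reductions of $T$.
\end{thm}
\begin{proof}
We claim that for $j\in K(T)$, the tree $U(j)$ has at least as many vertices as $T$. We also claim that, if the numbers are equal, then each internal vertex of $U(j)$ has two children and pairing $1$.

This is clear for a leaf. Otherwise $j$ is a flow tree which contains a letter from each $K(T_i)$ and has an internal vertex, so the inequality follows by induction. In the case of equality, $j$ has only one internal vertex, whose children are single letters, one from each $K(T_i)$. Their charges are linearly independent and span a plane, so $r=2$. Their pairing is nonzero, so it is $1$. Equality also holds for each of these letters, and the claims follow.

If $T$ is not a leaf, then in the case of equality $U(j)$ contains a cherry. By (\ref{eq:size}), each step which does not fail therefore either lowers the size, or keeps the size and raises the number of vertices. A tree of size at most $s$ has fewer than $2s$ vertices, which gives the bound. The formula follows by iterating (\ref{eq:rec}), since a leaf has value $1$.
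\end{proof}

\section{Evaluation of monomial traces and irreducible characters}\label{s:eval}

Let $p$ be a circulation on a ladder. A \emph{history} of $p$ of \emph{type} $\lambda$ is a flow tree $S\in\mathcal F_\lambda(p)$ together with a reduction of $U(S)$. Its index is that of the reduction. The series $A_T$ play no part in this definition, which involves only pairings, multiplicities, positions and the inequalities of Definition~\ref{d:flow}. Theorems~\ref{t:trees} and~\ref{t:red} give
\begin{equation}\label{eq:general}
 [z^p]\hat m_\lambda=\sum_Hv^{\ind(H)},
\end{equation}
where $H$ varies over the histories of $p$ of type $\lambda$.

\begin{thm}\label{t:main}
Let $D$ be a product of the form \eqref{eq:D}, and let $\lambda\vdash n$. Then
\begin{equation}\label{eq:main}
 \phi_q^\lambda(D)=\sum_Hq^{(\ell(D)+\ind(H))/2},
 \qquad
 \chi_q^\lambda(D)=\sum_{(H,Y)}q^{(\ell(D)+\ind(H))/2}.
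\end{equation}
In the first sum, $H$ is a history of $p_D$ of type $\lambda$. In the second, $H$ is a history of $p_D$ of any type $\mu\vdash n$, and $Y$ is a semistandard Young tableau of shape $\lambda$ and content $\mu$.
\end{thm}
\begin{proof}
Combine Proposition~\ref{p:trace} with (\ref{eq:general}), and then apply (\ref{eq:kostka}).
\end{proof}

The left sides of (\ref{eq:main}) lie in $\Z[q]$ and no terms cancel. So all the exponents are nonnegative integers, and $\phi_q^\lambda(D)\in\N[q]$.

For an example, take $n=3$, $\lambda=21$ and $D=(1+T_{s_1})(1+T_{s_2})(1+T_{s_1})$. The ladder has six rungs. Let $x,y$ be the faces of levels $1,2$ which meet the cut, and let $w$ be the face of level $1$ between the second and fifth rungs. Then $p_D-p_{21}=\be_x+\be_y+\be_w$, and the nonzero pairings among these letters and $*$ are given by
\[
 \omega(\be_x,\be_*)=\omega(\be_y,\be_*)=\omega(\be_w,\be_*)=\omega(\be_x,\be_y)=1 .
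\]
The only admissible flow tree is $[w,[x,[y,*]]]$, with pairings $1,2,1$ from the root down. Pruning replaces $[y,*]$ by a leaf. The unfolding of the resulting tree has two letters of degree $1$ and position $0$. They have indices $1$ and $-1$, and both of their trees prune to a leaf. Therefore
\[
 \phi_q^{21}(D)=q^{(3+1)/2}+q^{(3-1)/2}=q^2+q .
\]
There is no history of type $111$, since $p_D-p_{111}\notin\N I$. Thus $\chi_q^{21}(D)=\epsilon_q^{21}(D)=q+q^2$, in agreement with the computation in \cite[Sec.\,5]{KLS}.

Recall that a counting function belongs to $\SP$ if it counts objects which have polynomial size and can be recognized in polynomial time.

\begin{thm}\label{t:sharp}
The coefficients $[q^k]\phi_q^\lambda(D)$ and $[q^k]\chi_q^\lambda(D)$ are $\SP$ functions of $n$ (in unary), $\lambda$, $k$ and $(J_1,\dots,J_m)$.
\end{thm}
\begin{proof}
The ladder has $O(nm+n)$ faces and $p_D$ has heights at most $n$. So $s=1+|p_D-p_\lambda|$ is polynomially bounded. By (\ref{eq:size}) and Theorem~\ref{t:red}, a history involves at most $2s^2+1$ steps, and each of its trees has size at most $s$. These trees have fewer than $2s$ vertices and multiplicities at most $s$.

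The pairings in the first tree are polynomially bounded. Induction on Definition~\ref{d:unfold} gives $|\tw(\be_j,\be_{j'})|\le\size U(j)\cdot\size U(j')$, so the pairings in all later trees are at most $s^2$. Let $M$ be a common bound.

A letter $j\in K_1(T)$ is a nested bracketed word whose innermost symbols are at most $s$ integers, the greatest being $0$. If two letters of degree at most $s$ in one of the intermediate alphabets are adjacent, then they contain integers differing by less than $s^2M$. Since charges are connected, all integers in $j$ lie in $[-s^3M,0]$. Thus histories have polynomial size. The same estimate shows that only polynomially many terms of (\ref{eq:ind}) need to be computed.

It remains to test admissibility, for which we may restrict to the letters which occur. In passing from a flow tree of charge $\gamma$ to its children, we replace $\zeta$ by the stability
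\[
 u\mapsto\zeta\Big(u-\frac{\omega(u,\gamma)}{\omega(\gamma',\gamma)}\,\gamma'\Big),
\]
where $\gamma'$ is the charge of a child not parallel to $\gamma$. So every stability encountered is (\ref{eq:start}) or (\ref{eq:zetagamma}), composed with at most $s$ rational matrices of polynomial bit size. All sign tests therefore take polynomial time, as do pruning, comparing bracketed words, and checking that $Y$ is semistandard.
\end{proof}

Billey and Warrington \cite[Thm.\,1]{BW} proved that $\wC_w$ equals the product (\ref{eq:wiring}) for a reduced expression of $w$, whenever $w$ is $321$-hexagon-avoiding. This gives the following.

\begin{cor}
If $w$ is $321$-hexagon-avoiding, then $\phi_q^\lambda(\wC_w)$ and $\chi_q^\lambda(\wC_w)$ are given by \eqref{eq:main}, applied to any reduced expression for $w$.
\end{cor}

The same rule covers the first column of the table in Section~\ref{s:intro}. Let $h:[n]\to[n]$ be weakly increasing with $h(i)\ge i$, and let $\Gamma$ be the graph with edges $\{i,j\}$ for $i<j\le h(i)$. Its chromatic quasisymmetric function is $X_\Gamma=\sum_\kappa q^{\operatorname{asc}(\kappa)}x_{\kappa(1)}\cdots x_{\kappa(n)}$. Here $\kappa$ varies over proper colorings, and $\operatorname{asc}(\kappa)$ counts the edges $\{i<j\}$ with $\kappa(i)<\kappa(j)$.

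Define a circulation $p_\Gamma$, beginning with flow $1$ on each wire. For $j=2,\dots,n$, place a rising rung of level $j-1$ with flow $\#\{i<j\mid h(i)\ge j\}$. Follow it, for each $i<j$ with $h(i)=j$ in increasing order, by falling rungs of levels $j-1,\dots,i$ with flow $1$. Add rungs of flow $0$ as needed.

\begin{cor}\label{c:chromatic}
If $\Gamma$ has $N$ edges, then the coefficient of $e_\lambda$ in $X_\Gamma$ is $\sum_Hq^{(N+\ind(H))/2}$, where $H$ varies over the histories of $p_\Gamma$ of type $\lambda$. The coefficient of $q^ke_\lambda$ is a $\SP$ function of $h$, $\lambda$ and $k$.
\end{cor}
\begin{proof}
Consider a decomposition of $p_\Gamma$ into simple circulations, and let $\kappa(i)$ be the color on wire $i$ at the cut. If $h(i)>i$, then the unit which falls from wire $h(i)$ to wire $i$ passes only empty wires and remains on wire $i$ until the cut. So it has color $\kappa(i)$. Thus $\kappa$ determines the decomposition, and the colors on each edge are distinct exactly when $\kappa$ is proper.

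By (\ref{eq:local}), an edge $\{i<j\}$ contributes once when $\kappa(i)$ rises to wire $j$, and once when it falls from wire $h(i)$. Its total contribution is $v^{-1}$ if it is an ascent and $v$ otherwise. Since the $\hat e_k$ commute, we may reverse the order of the colors. We obtain
\[
 X_\Gamma=v^N\sum_{\lambda\vdash n}\big([z^{p_\Gamma}]\hat e_\lambda\big)m_\lambda
 =v^N\sum_{\lambda\vdash n}\big([z^{p_\Gamma}]\hat m_\lambda\big)e_\lambda ,
\]
the second equality being the dual Cauchy identity. Now apply (\ref{eq:general}) and the proof of Theorem~\ref{t:sharp}.
\end{proof}

\section{Open problems}\label{s:probs}

By (\ref{eq:kostka}), both $\phi_q^\lambda(D)$ and $\chi_q^\lambda(D)$ are bounded coefficientwise by $\epsilon_q^{\lambda^\top}(D)$. For the products (\ref{eq:wiring}), the last polynomial counts the column-strict path tableaux of shape $\lambda$ in \cite{KLS}. Our proof does not match histories with such tableaux in a natural way.

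\begin{prob}
Give a nonrecursive description of sets of path tableaux whose generating functions are $\chi_q^\lambda(D)$ and $\phi_q^\lambda(D)$.
\end{prob}

Expressing a general Kazhdan--Lusztig element in terms of the products (\ref{eq:D}) involves subtraction, so Theorem~\ref{t:main} gives no rule for it. A solution of the following problem would prove the positivity conjectured by Haiman \cite{Haiman}.

\begin{prob}
Let $D$ be the product \eqref{eq:wiring} for a reduced expression of $w$. Find a set of histories of $p_D$ whose generating function is $\phi_q^\lambda(\wC_w)$.
\end{prob}

\end{document}
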